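\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Cok}{\operatorname{Coker}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\E}{\mathbf E}
\newcommand{\U}{\mathbf U}
\newcommand{\V}{\mathbf V}
\newcommand{\bL}{\mathbf L}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\SDH}{\mathcal{SDH}_{\Z/1}(X)}
\newcommand{\hT}{\widehat T}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
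\numberwithin{equation}{section}

\title[Semi-derived Hall algebras of elliptic curves]{Semi-derived Hall algebras of elliptic curves, the Kauffman skein algebra of the torus and Koornwinder operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spherical part of the semi-derived Hall algebra of $\Z/1$-graded complexes of coherent sheaves on an elliptic curve over a finite field. These algebras are specializations of one algebra $\E$, which is flat over a ring of two parameters $\sigma,\bar\sigma$ and has a PBW basis and an action of $SL_2(\Z)$.

At $\sigma\bar\sigma=1$, the algebra $\E$ becomes the Kauffman (Dubrovnik) skein algebra of the torus. For generic parameters, it maps onto the spherical double affine Hecke algebra of type $C^\vee C_n$ for every $n$, and no non-zero element is killed by all these maps. Thus $\E$ is a counterpart of the elliptic Hall algebra in types $B$, $C$, $D$.
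\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The elliptic Hall algebra was introduced by Burban and Schiffmann \cite{BS}. It is the Drinfeld double of the spherical Hall algebra of an elliptic curve over a finite field, and it depends only on the Frobenius eigenvalues $\sigma,\bar\sigma$ of the curve. It has two other descriptions, both of type $A$. Schiffmann and Vasserot \cite{SV1} identified it with the stable limit of the spherical double affine Hecke algebras (DAHA) of $GL_n$. Morton and Samuelson \cite{MS} showed that at $\sigma\bar\sigma=1$ it becomes the HOMFLYPT skein algebra of the torus.

Both of these objects have analogues for the other classical types. The DAHA of type $C^\vee C_n$ governs the Koornwinder polynomials \cite{K,Sa}. The skein theory of types $B$, $C$, $D$ is that of the Kauffman polynomial, and Morton, Pokorny and Samuelson \cite{MPS} found a presentation of its algebra for the torus. Their theorem leaves the problem of finding the missing third object. Does the Kauffman skein algebra have a two-parameter deformation coming from a Hall algebra, and is this deformation a stable limit of spherical DAHAs? To our knowledge, neither question has been answered.

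Our tool is the semi-derived Hall algebra of Gorsky \cite{G}, which grew out of Bridgeland's work \cite{B}. One counts extensions of periodic complexes and inverts the classes of the acyclic ones. The result is free over a quantum torus, has a basis indexed by the objects of the periodic derived category, and is preserved by suitable derived equivalences. Lu and Peng \cite{LP} removed the need for projective objects in the hereditary case. Lu and Wang \cite{LW} used period one to realize $\imath$quantum groups, and Lu, Ruan and Wang \cite{LRW} obtained the $q$-Onsager algebra from the projective line in this way. Hall algebras of odd-periodic triangulated categories were defined by Xu and Chen \cite{XC}; see \cite{CLR} for the comparison.

In this article we answer both questions affirmatively, using complexes of period one on an elliptic curve. In period one, an object is identified with its shift. This matches the passage from oriented to unoriented curves on the torus. Derived invariance is the main point: it lets us compute each of the products $T_\bx*T_\by$ and $T_\by*T_\bx$ of two non-collinear generators as an ordinary Hall product, in two different hearts. The two hearts give the two terms of the Kauffman commutation relation.

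The paper is organized as follows. Section 2 collects the results that we use. In Section 3, we describe the semi-derived product and its invariance. In Section 4, we construct the generic algebra $\E$ and prove that it has a PBW basis (Theorem \ref{free}). In Section 5, we identify its specialization at $\sigma\bar\sigma=1$ with the skein algebra (Theorem \ref{skein}). Section 6 describes the relations between its generators of rank at most one. In Section 7, we let $\E$ act by difference operators, one generator acting as Koornwinder's operator. In Section 8, we prove that the image is the spherical DAHA, with all six parameters generic, and that these representations are jointly faithful (Theorem \ref{daha}). We do not study special values of the DAHA parameters.

Several techniques are borrowed. Formula \eqref{hopf} is an instance of the $\imath$Hopf product of \cite{CLPRW}. The lattice in Section 4 comes from Drinfeld's duality principle \cite{D}. The relations in Section 6 are genus one versions of those in \cite{LRW}. The operators in Section 7 are modelled on the vector representation of \cite{FFJMM} and on van Diejen's product form of the constant term \cite{vD}. The argument with leading terms in Section 8 is familiar from Coulomb branches \cite{BFN}.

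\section{Preliminaries}

\subsection{Hall algebras}
Let $X$ be an elliptic curve over $\F_q$. Put $v=q^{1/2}$ and $h=v-v^{-1}$. The class (rank, degree) of a non-zero coherent sheaf lies in
$$\Z^2_+=\{(r,d): r>0,\text{ or } r=0,\ d>0\}.$$
The Euler form is $\langle\bx,\by\rangle=\det(\bx,\by)$. The Hall algebra $\mathcal H_X$ has a $\mathbb C$-basis of isomorphism classes of sheaves. Its product, coproduct and pairing are
\begin{gather*}
[A]\cdot[B]=\frac{v^{\langle A,B\rangle}}{|\Hom(A,B)|}\sum_{\xi\in\Ext^1(A,B)}[\operatorname{mt}(\xi)],\qquad
\Delta[A]=\sum_{N\subset A}v^{\langle A/N,N\rangle}[A/N]\otimes[N],\\
([A],[B])=\delta_{[A],[B]}\,|\Aut A|,
\end{gather*}
where $\operatorname{mt}(\xi)$ is the middle term. Each bihomogeneous component of $\Delta[A]$ is a finite sum, and $(a\cdot b,c)=(a\otimes b,\Delta c)$. Since the Euler form is skew-symmetric, Green's theorem says that $\Delta$ is multiplicative \cite{BS}. If $A,B$ are semistable and $A$ has the smaller slope, then $\Ext^1(A,B)=\Hom(B,A)=0$.

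\subsection{The spherical subalgebra}
Let $1_\bx$ be the sum of $[A]/|\Aut A|$ over the semistable sheaves of class $\bx$, and put $[m]=(v^m-v^{-m})/h$. For primitive $\bx\in\Z^2_+$, define $T_{m\bx}$ and $\theta_{m\bx}$ by
$$1+\sum_{m>0}1_{m\bx}z^m=\exp\sum_{m>0}\frac{T_{m\bx}}{[m]}z^m,\qquad
\sum_{m\ge0}\theta_{m\bx}z^m=\exp\Big(h\sum_{m>0}T_{m\bx}z^m\Big).$$
Collinear $T$'s commute. We write $B_k=T_{(1,k)}$, $H_m=T_{(0,m)}$ and $\theta_m=\theta_{(0,m)}$. We set $T_{-\bx}=T_\bx$, and we let $m(\bx)$ be the greatest common divisor of the coordinates of $\bx$.

A \emph{path} is a finite multiset $p$ in $(\Z^2\setminus0)/\pm\cong\Z^2_+$, and $\ell(p)$ is its cardinality. Fix a total order on $\Z^2_+$ refining the order by slope. Let $T_p$ be the product of the $T_\bx$, $\bx\in p$, in increasing order.

Let $v,s$ now be variables, and put $\sigma=s^2$, $\bar\sigma=v^2s^{-2}$ and
$$c_m=\frac{[m]}{m}v^{-m}(1-\sigma^m)(1-\bar\sigma^m),\qquad R=\mathbb C[v^{\pm1},s^{\pm1},(v+1)^{-1},c_1^{-1},c_2^{-1},\dots].$$
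Let $\K$ be the fraction field of $R$. The elements $\{m\}=s^m-s^{-m}$, $m\neq0$, are units of $R$. We have $hR=(v-1)R$ and $c_m\equiv-\{m\}^2\pmod h$.

A curve $X$, together with a square root of one of its Frobenius eigenvalues, gives a homomorphism $R\to\mathbb C$. Over a prime field $\F_q$, every integer $a$ with $a^2<4q$ is a trace of Frobenius. Hence an element of $R$ killed by all these homomorphisms is zero.

\begin{theorem}[{\cite[Sections 4--6]{BS}}]\label{bs}
\begin{enumerate}
\item The $T_p$ are pairwise orthogonal, and $(T_\bx,T_\bx)=c_{m(\bx)}/h$. The norm $(T_p,T_p)$ is the product of the norms of the factors and of the factorials of their multiplicities.
\item The $H_m$ are primitive, and
$$[H_m,B_k]=c_mB_{k+m},\qquad \Delta B_k=B_k\otimes1+\sum_{l\ge0}\theta_l\otimes B_{k-l}.$$
If $\bx,\by\in\Z^2_+$ are primitive and $\det(\by,\bx)=m(\bx+\by)$, then $[T_\bx,T_\by]=c_1\theta_{\bx+\by}/h$.
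\item The $T_p$ span a subalgebra. Its structure constants are the values of elements of $R$ that do not depend on $X$.
\end{enumerate}
\end{theorem}

Regard $T_p$ as an element of the $R$-algebra $\prod_X\mathcal H_X$. Then $\U=\bigoplus_pRT_p$ is a subalgebra. It is generated over $R$ by the $B_k$ and $H_m$. Indeed, let $\bx=m\bx_0$ have rank at least two, with $\bx_0$ primitive. Choose $\by$ of positive rank, smaller than that of $\bx$, with $\det(\by,\bx_0)=1$. Part (2), applied to $\bx-\by$ and $\by$, expresses $T_\bx$ through generators of smaller rank.

Put $P_\bx=T_\bx/\{m(\bx)\}$, and let $P_p$ be the corresponding monomials. Then
$$\varphi_\bx:=(P_\bx,P_\bx)\in-h^{-1}+R.$$

\begin{theorem}[\cite{MS}]\label{ms}
In $\U/h\U$, we have $[P_\bx,P_\by]=\{\det(\bx,\by)\}P_{\bx+\by}$ for all $\bx,\by\in\Z^2_+$.
\end{theorem}

\subsection{The Kauffman skein algebra}
Let $\mathcal K$ be the algebra of framed unoriented links in the thickened torus, modulo the Dubrovnik skein relations with parameter $s-s^{-1}$. We take it over the field of rational functions in $s$ and the framing variable.

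\begin{theorem}[\cite{MPS}]\label{mps}
The algebra $\mathcal K$ has generators $D_\bx=D_{-\bx}$, for $\bx\in\Z^2\setminus0$, which are permuted by the mapping class group $SL_2(\Z)$. Its defining relations are
\begin{equation}\label{kauff}
[D_\bx,D_\by]=\{\det(\bx,\by)\}(D_{\bx+\by}-D_{\bx-\by}),
\end{equation}
where the right hand side is zero for collinear $\bx,\by$.
\end{theorem}

\section{The $\Z/1$-graded semi-derived Hall algebra}

\subsection{Multiplication}
A $\Z/1$-graded complex is a sheaf with an endomorphism of square zero. The twisted semi-derived Hall algebra of such complexes is free over a central torus of acyclic complexes, with a basis given by the sheaves with zero differential. Setting the torus equal to $1$ gives the following algebra \cite{LRW,CLR}. We take its multiplication formula as the definition.

\begin{definition}
The algebra $\SDH$ is the vector space $\mathcal H_X$ with the product
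\begin{equation}\label{star}
[A]*[B]=\sum_{f\in\Hom(A,B)}v^{\langle\Ker f,\Cok f\rangle-\langle A,B\rangle}\,[\Ker f]\cdot[\Cok f].
\end{equation}
\end{definition}

The term with $f=0$ is $[A]\cdot[B]$. If $I$ is the image of $f$, then the exponent equals $\langle I,\Ker f\rangle+\langle\Cok f,I\rangle$. A morphism $f$ is the same as an isomorphism from a quotient of $A$ to a subsheaf of $B$. Hence, in Sweedler's notation,
\begin{equation}\label{hopf}
a*b=\sum(a_1,b_2)\,a_2\cdot b_1.
\end{equation}
This shows associativity: both $(a*b)*c$ and $a*(b*c)$ equal
$$\sum(a_1,b_3)(a_2,c_2)(b_1,c_3)\,a_3\cdot b_2\cdot c_1.$$
If $\tau$ denotes the coefficient of $[0]$, then $\tau(a*b)=(a,b)$. In particular, $\tau$ vanishes on $*$-commutators.

The \emph{type} of a sheaf is the pair (rank, degree of the torsion subsheaf). We order types lexicographically; this is a well-order. Each $T_p$ is supported on sheaves of a single type.

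\begin{lemma}\label{type}
Let $\bx_1,\dots,\bx_l\in\Z^2_+$, with the vectors of rank zero coming last. Then $T_{\bx_1}\cdots T_{\bx_l}$ is supported on a single type, and $T_{\bx_1}*\dots*T_{\bx_l}-T_{\bx_1}\cdots T_{\bx_l}$ is supported on smaller types.
\end{lemma}

\begin{proof}
Multiply from right to left. At each step, either $A$ is a vector bundle or both $A$ and $B$ are torsion. In both cases, the terms of \eqref{star} with $f=0$ have type equal to the sum of the types of $A$ and $B$. Let $f\ne0$. If its image has positive rank, then the rank drops. Otherwise the image lies in the torsion of $B$, and the degree of the torsion drops.
\end{proof}

\subsection{Derived invariance}
Tensoring with a line bundle of degree one and the Fourier--Mukai transform generate a group of autoequivalences of $\mathcal D^b(X)$. It acts on classes through all of $SL_2(\Z)$. Up to shift, its elements restrict to exact equivalences between the categories of semistable sheaves of fixed slope \cite{BS}.

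\begin{proposition}\label{inv}
Let $\Phi$ belong to this group and have image $g\in SL_2(\Z)$. Then $[A]\mapsto[\bigoplus_iH^i\Phi A]$ is an automorphism of $\SDH$, and it sends $T_p$ to $T_{gp}$.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the derived category of $\Z/1$-graded complexes of quasi-coherent sheaves with coherent homology. Since $X$ is a smooth curve, every object is isomorphic to its homology, and $\Hom_{\mathcal D}(A,B)=\Hom(A,B)\oplus\Ext^1(A,B)$.

The cone of $(f,\xi)$ is the sheaf $\operatorname{mt}(\xi)$ with the differential $\operatorname{mt}(\xi)\to A\xrightarrow{f}B\to\operatorname{mt}(\xi)$. Its homology is the middle term of the image of $\xi$ under the surjection $\Ext^1(A,B)\to\Ext^1(\Ker f,\Cok f)$. Therefore \eqref{star} can be written as
$$[A]*[B]=|\Hom_{\mathcal D}(A,B)|^{-1/2}\sum_{\delta\in\Hom_{\mathcal D}(A,B)}[\operatorname{Cone}\delta].$$
Using a \v Cech resolution, $\Phi$ is computed by a bounded complex of exact functors. By totalization, it induces a triangle functor on $\mathcal D$, compatible with the natural functor $\mathcal D^b(X)\to\mathcal D$. This functor is an equivalence, by the description of objects and morphisms. It therefore preserves the last formula.

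On each slope, $\Phi$ preserves the ordinary product and permutes the $1_\bx$. For semistable sheaves $M_i$ of increasing slopes, we have
$$[M_1]\cdots[M_k]=v^{-\sum_{i<j}|\langle M_i,M_j\rangle|}\,[M_1\oplus\dots\oplus M_k].$$
The right hand side is symmetric in the $M_i$, and its exponent is preserved by $\Phi$. Hence $T_p\mapsto T_{gp}$.
\end{proof}

\section{The generic algebra}

\begin{definition}
Let $\E$ be the $R$-subalgebra of $\prod_X\SDH$ generated by the $T_\bx$. Let $T^*_p$ be the $*$-product of the $T_\bx$, $\bx\in p$, in increasing order.
\end{definition}

\begin{theorem}\label{free}
The algebra $\E$ is a free $R$-module with basis $\{T_p^*\}$. The group $SL_2(\Z)$ acts on it by $T_\bx\mapsto T_{g\bx}$. For each $X$, the specialization $\E\otimes_R\mathbb C$ is the subalgebra of $\SDH$ generated by the $T_\bx$.
\end{theorem}

The difficulty is that the pairing in \eqref{hopf} has poles at $h=0$, so that $\U$ is not closed under $*$. We first rescale the generators. Put
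$$\hT_p=h^{\ell(p)}T_p,\qquad\hT^*_p=h^{\ell(p)}T^*_p,\qquad\bL=\bigoplus_pR\hT_p.$$

\begin{lemma}\label{lattice}
\begin{enumerate}
\item The module $\bL$ is closed under the product $\cdot$ and under the components of $\Delta$. It is commutative modulo $h$.
\item It is closed under $*$, and $a*b\equiv a\cdot b\pmod{h\bL}$ for $a,b\in\bL$.
\item The $\hT_p^*$ form a basis of $\bL$, and $\hT^*_p\equiv\hT_p\pmod{h\bL}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha\in R$ be the coefficient of $T_{p''}$ in $T_p\cdot T_{p'}$, and let $\beta$ be the coefficient of $T_p\otimes T_{p'}$ in $\Delta T_{p''}$. The algebra $\U$ is generated by the $B_k$ and $H_m$. By Theorem \ref{bs}(2), their coproducts have coefficients in $R$, and they are primitive modulo $h$. Thus $\beta\in R$, and $\beta$ is symmetric in $p,p'$ modulo $h$. By adjointness and Theorem \ref{bs}(1),
\begin{equation}\label{dual}
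\alpha=u\,h^{\ell(p'')-\ell(p)-\ell(p')}\beta,
\end{equation}
where $u\in R^\times$ is symmetric in $p,p'$. So in the basis $\hT_p$, the product has structure constants $u\beta$ and the coproduct has structure constants $u^{-1}\alpha$. This proves (1).

Take $a=\hT_p$ and $b=\hT_{p'}$ in \eqref{hopf}. The class of $a_1$ is the class of a quotient of a sheaf in the support of $a$, and also of a subsheaf of a sheaf in the support of $b$. It therefore lies in a finite set independent of $X$. The zero class contributes $a\cdot b$. The other classes contribute elements of $h\bL$, because $(\hT_r,\hT_r)\in h^{\ell(r)}R$ for every path $r$. This proves (2).

By Lemma \ref{type}, the $\hT_p^*$ are unitriangular with respect to the $\hT_p$. Together with (2), this gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
By Lemma \ref{lattice}, the $*$-commutator of $\hT_\bx$ and $\hT_\by$ is $\sum_pn_p\hT_p$ with all $n_p\in hR$. Applying $\tau$, we get $n_\emptyset=0$. By part (3) of the lemma,
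\begin{equation}\label{comm}
[\hT_\bx,\hT_\by]_*=\sum_pn'_p\hT^*_p,\qquad n_p'\equiv n_p\pmod{h^2}.
\end{equation}
In particular, $n'_p\in hR$ for all $p$, and $n'_\emptyset\in h^2R$.

Fix $k$, and let $\bL_k$ be the span of the elements $h^{\max(k-\ell(p),0)}\hT_p^*$. Call $h^jw$ a \emph{term of level} $j$ if $w$ is a $*$-word in the $\hT_\bx$ of length at least $k-j$. By \eqref{comm}, reordering such a word changes the term by an $R$-linear combination of terms of levels $j+1$ and $j+2$. Ordered terms lie in $\bL_k$. So do all terms of level at least $k$, since $h^k\bL\subset\bL_k$. By descending induction on the level, all terms lie in $\bL_k$.

In particular, every word of length $k$ lies in $\bL_k$. Dividing by $h^k$, we see that every $*$-word in the $T_\bx$ is an $R$-linear combination of the $T_p^*$. For each $X$, the $T_p^*$ are linearly independent, by Theorem \ref{bs}(1) and Lemma \ref{type}. This proves the first and the last statements. The second one is Proposition \ref{inv}.
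\end{proof}

\section{The skein specialization}

\begin{theorem}\label{skein}
In $\E/h\E$, the elements $P_\bx$ satisfy the relations \eqref{kauff}, and these are defining relations. Hence, after extending scalars to the ground field of $\mathcal K$, the assignment $D_\bx\mapsto P_\bx$ is an $SL_2(\Z)$-equivariant isomorphism from $\mathcal K$ to $\E/h\E$.
\end{theorem}

The proof needs one term of order $h$ in the ordinary product.

\begin{lemma}\label{square}
Let $\bz$ have positive rank, let $\bw\in\Z^2_+$ have rank zero, and put $e=\det(\bz,\bw)$. The coefficient of $P_\bz^2$ in $P_{\bz+\bw}\cdot P_{\bz-\bw}$ is $-h\{e\}^2/2$ modulo $h^2$.
\end{lemma}

\begin{proof}
Put $\bx=\bz+\bw$ and $\by=\bz-\bw$. We compute
$$(P_\bx\cdot P_\by,P_\bz^2)=(\Delta P_\bx\cdot\Delta P_\by,P_\bz\otimes P_\bz)$$
modulo $R$. By \eqref{dual}, a term $P_p\otimes P_{p'}$ of $\Delta P_\bx$ or $\Delta P_\by$ has coefficient in $h^{\ell(p)+\ell(p')-1}R$. Also $(\U,P_\bz)\subset h^{-1}R$. So we only need the products in which one factor is a primitive term and the other has $\ell(p)+\ell(p')\le2$.

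The product must have bidegree $(\bz,\bz)$, and $-\bw\notin\Z^2_+$. This leaves two candidates:
$$(P_\bw\otimes P_\bz)(P_\by\otimes1)\qquad\text{and}\qquad(P_\bz\otimes P_\bw)(1\otimes P_\by).$$
The second does not occur, since the ordered monomial $P_\bz\cdot P_\bw$ is orthogonal to $P_\bx$. The first contributes
$$\varphi_\bw^{-1}\,(P_\bx,P_\bw\cdot P_\bz)\,(P_\bw\cdot P_\by,P_\bz).$$
By orthogonality, both products here can be replaced by commutators. By Theorem \ref{ms}, each of the two pairings is $\{e\}h^{-1}$ modulo $R$. The total is thus $-\{e\}^2h^{-1}$ modulo $R$. It remains to divide by $(P_\bz^2,P_\bz^2)=2\varphi_\bz^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{skein}]
If $\bx,\by$ are collinear, we may assume that they have rank zero. They are then primitive for $\Delta$, and they $*$-commute by \eqref{hopf}. Otherwise, by antisymmetry, we may assume that $d=\det(\bx,\by)<0$. Put
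$$C(\bx,\by)=P_\bx*P_\by-P_{\{\bx,\by\}}.$$
Choose any $g\in SL_2(\Z)$ with $g\bx,g\by\in\Z^2_+$. Then $g\bx$ has the larger slope, so only $f=0$ contributes to $P_{g\bx}*P_{g\by}$. By Proposition \ref{inv},
\begin{equation}\label{rotate}
C(\bx,\by)=g^{-1}(P_{g\bx}\cdot P_{g\by}-P_{g\by}\cdot P_{g\bx}).
\end{equation}
We also have $\det(\by,-\bx)=d<0$ and $P_{-\bx}=P_\bx$. Hence
$$[P_\bx,P_\by]_*=C(\bx,\by)-C(\by,-\bx).$$
Write this element as $\sum\alpha_pP_p=\sum\beta_pP^*_p$. By \eqref{comm}, we have $\alpha_p\in h^{\ell(p)-1}R$ and $\beta_p\equiv\alpha_p\pmod{h^{\ell(p)}}$. Thus $\beta_p\in hR$ for $\ell(p)\ge2$. For $\ell(p)=1$, we use \eqref{rotate} and Theorem \ref{ms}, and obtain
$$[P_\bx,P_\by]_*\equiv\{d\}(P_{\bx+\by}-P_{\bx-\by})+\beta_\emptyset\pmod{h\E}.$$

We show that $\beta_\emptyset\in hR$. Let $p\neq\emptyset$ have smallest element $\bz$, and let $p'$ consist of the remaining elements. Since $(\hT_\bz,\bL)\subset hR$, we have
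$$\tau(\hT^*_p)=(\hT_\bz,\hT_{p'}^*)\equiv(\hT_\bz,\hT_{p'})\pmod{h^2}.$$
So $\beta_p\tau(P_p^*)\in hR$ unless $p=\{\bz,\bz\}$. Applying $\tau$ to the commutator gives
$$\beta_\emptyset\equiv-\sum_\bz\alpha_{\{\bz,\bz\}}\varphi_\bz\pmod h.$$
By \eqref{rotate}, the sum is zero unless $\bx=\bz+\bw$ and $\by=\bz-\bw$ for lattice vectors $\bz,\bw$. In that case, $C(\bx,\by)$ contributes only to $P_\bz^2$, and $C(\by,-\bx)$ only to $P_\bw^2$.

Choose $g$ so that $g\bw\in\Z^2_+$ has rank zero. By Lemma \ref{square}, the first contribution is $-h\{d/2\}^2/2$ modulo $h^2$. The pair $(\by,-\bx)$ has the same determinant, so the second contribution is the same. They enter with opposite signs, and $\varphi_\bz-\varphi_\bw\in R$. Hence $\beta_\emptyset\in hR$.

The relations \eqref{kauff} allow one to order any word, and the ordered monomials form a basis of $\E/h\E$ by Theorem \ref{free}. So the relations are defining. The last statement follows from Theorem \ref{mps}.
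\end{proof}

\section{Generators of rank at most one}

We now work over $\K$. By Lemma \ref{lattice}, $\E_\K$ and $\U_\K$ coincide as vector spaces. Put $(q_1,q_2,q_3)=(\sigma,\bar\sigma,v^{-2})$, so that $q_1q_2q_3=1$, and set
$$g(z,w)=\prod_{l=1}^3(z-q_lw),\qquad G(z)=-\frac{g(1,z)}{g(z,1)}=\exp\Big(h\sum_{m>0}c_mz^m\Big),\qquad\gamma=\frac{c_1}h.$$
We use the series $B(z)=\sum_{k\in\Z}B_kz^k$, $\theta(z)=\sum_{m\geq0}\theta_mz^m$ and $\delta(z)=\sum_{k\in\Z}z^k$.

\subsection{The ordinary product}
For a Laurent polynomial $f(z_1,\dots,z_r)$, let $B[f]$ be obtained by replacing each monomial $z_1^{k_1}\cdots z_r^{k_r}$ by the word $B_{k_1}\cdots B_{k_r}$. Let $\Lambda_r$ be the ring of symmetric Laurent polynomials in $r$ variables.

Let $\V=\bigoplus_r\V_r$ be the subalgebra of $(\U_\K,\cdot)$ generated by the $B_k$, graded by rank. Let $Q$ be the algebra generated by the $B_k$ subject to
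$$g(z,w)B(z)B(w)+g(w,z)B(w)B(z)=0.$$

\begin{theorem}[\cite{S,NSS,SV2}]\label{shuffle}
There is a surjection $Q\to\V$ fixing the $B_k$. Its kernel is generated by its part $\mathcal N$ of rank three. Multiplication of $f$ by elements of $\Lambda_r$ makes $\V_r$ a torsion-free $\Lambda_r$-module of rank one.
\end{theorem}

A \emph{wheel} is an unordered triple of the form $\{u,q_1u,q_1q_2u\}$ or $\{u,q_2u,q_1q_2u\}$. These two families are disjoint, and inversion exchanges them.

\begin{lemma}\label{wheel}
The finitely generated $\Lambda_3$-module $\mathcal N$ is supported on wheels.
\end{lemma}

\begin{proof}
The module $Q_3$ is the quotient of $\K[z_1^{\pm1},z_2^{\pm1},z_3^{\pm1}]$ by $I_1+I_2$, where $I_i$ consists of the products of $g(z_{i+1},z_i)$ with polynomials symmetric in $z_i,z_{i+1}$.

Pass to the algebraic closure of $\K$ and complete at a triple that is not a wheel. Draw an arrow $u\to u'$ between two of its entries if $u'=q_lu$ for some $l$. There is no oriented cycle, so we can order the distinct entries totally, with all arrows increasing. The completed polynomial ring is a direct sum of power series rings, one for each arrangement of the triple.

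Suppose that an arrangement has entries $u>u'$ in positions $i,i+1$. Then $g(u',u)\ne0$, and $I_i$ expresses its summand through the summand with these entries exchanged. Hence the summand of the weakly increasing arrangement maps onto the completion of $Q_3$.

On this summand, divide by the unit $\prod g(z_j,z_i)$, taken over the positions $i<j$ with equal entries. For equal adjacent entries, $I_i$ then contains all series symmetric in $z_i,z_{i+1}$. The quotient by these series is generated by the product of the Vandermonde determinants of the blocks of equal entries. So the completion of $Q_3$ is cyclic. Since its quotient by $\mathcal N$ has rank one, $\mathcal N$ vanishes at this triple.
\end{proof}

\subsection{The semi-derived product}
Formula \eqref{hopf} and Theorem \ref{bs} give
\begin{gather*}
H_m*B_k=H_m\cdot B_k,\qquad B_k*H_m=B_k\cdot H_m+c_mB_{k-m},\\
B(z)*B(w)=B(z)\cdot B(w)+\gamma\,\delta(zw)\theta(w).
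\end{gather*}
For an ordinary polynomial $b$ in the $H$'s, they give $H_m*b=H_m\cdot b+(c_m/h)\,\partial b/\partial H_m$. Hence, computing the exponential with $*$, we have
\begin{equation}\label{theta}
\theta(z)=G(z^2)^{-1/2}\exp\Big(h\sum_{m>0}H_mz^m\Big).
\end{equation}
From now on, products in $\E$ are written without $*$. We have obtained the relations
\begin{gather}
[H_m,H_{m'}]=0,\qquad[H_m,B_k]=c_m(B_{k+m}-B_{k-m}),\label{R1}\\
g(z,w)B(z)B(w)+g(w,z)B(w)B(z)=\gamma\,\delta(zw)\big(g(z,w)\theta(w)+g(w,z)\theta(z)\big).\label{R2}
\end{gather}
Let $\widetilde\E$ be the $\K$-algebra with generators $B_k,H_m$ and these relations, where $\theta(z)$ is defined by \eqref{theta}. Let $J\subset\K[\xi_1,\xi_2,\dots]$ be the ideal of polynomials that vanish at
\begin{equation}\label{xi}
\xi_m=c_m\sum_{l=1}^3(u_l^m-u_l^{-m})
\end{equation}
for every wheel $\{u_1,u_2,u_3\}$.

\begin{proposition}\label{pres}
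Choose polynomials $f$ representing bases of the spaces $\V_r$. The products of the $B[f]$ with the monomials in the $H_m$ form a basis of $\E_\K$.

The kernel of $\widetilde\E\to\E_\K$ is generated by elements $S$ with the following property: for every $\pi\in J$, some power of $\pi(\ad H_1,\ad H_2,\dots)$ kills $S$.
\end{proposition}

\begin{proof}
The corresponding ordinary products span $\U_\K$, by Theorem \ref{bs}(2). They are independent, since $\V$ is supported on vector bundles and the monomials in the $H_m$ on torsion sheaves. Lemma \ref{type} now gives the first statement.

Let $F_r\subset\widetilde\E$ be the span of the words containing at most $r$ letters $B$. The map $Q\to\V$ is bijective in ranks at most two. So $F_2$ is spanned by the chosen products with $r\le2$, and it maps isomorphically onto the part of $\E_\K$ of rank at most two.

Let $f$ represent an element of $\mathcal N$. By Lemma \ref{type}, there is an element $S_f$ of the kernel with $S_f-B[f]\in F_2$. By Theorem \ref{shuffle} and induction on $r$, the chosen products span the quotient of $\widetilde\E$ by the $S_f$. So the $S_f$ generate the kernel.

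The operator $\ad H_m$ preserves $F_2$, and it acts on $B[f]$ by multiplying $f$ by $c_m\sum_l(z_l^m-z_l^{-m})$. By Lemma \ref{wheel}, a power of $\pi\in J$ therefore sends $f$ to zero in $Q_3$. This power sends $S_f$ to an element of the kernel lying in $F_2$, which is zero.
\end{proof}

\section{Koornwinder operators}

Let $\F$ be an algebraic closure of $\K(a_1,a_2,a_3,a_4)$, and put $a=(a_1a_2a_3a_4)^{1/2}$. Set $t=q_2^{-1}$ and $t^{1/2}=s/v$. Define
$$\rho(u)=t^{-1/2}\frac{1-tu}{1-u},\qquad\psi(u)=\frac{(1-su/t)(1-tu/s)}{(1-su)(1-u/s)},\qquad\Pi(u)=\prod_{l=1}^4(1-a_lu).$$
One checks directly that
\begin{equation}\label{psi}
\psi(u)=\psi(u^{-1}),\qquad\psi(su)=\rho(u)\rho(q_1^{-1}u^{-1}),\qquad\psi(u)/\psi(q_1u)=G(su).
\end{equation}

Fix $n\geq1$ and variables $x_1,\dots,x_n$. For $i\in I=\{\pm1,\dots,\pm n\}$, put $x_{-i}=x_i^{-1}$ and $y_i=sx_i$. Let $\Gamma_i$ be the shift $x_i\mapsto q_1x_i$, so that $\Gamma_{-i}=\Gamma_i^{-1}$. For $\mu\in\Z^n$, write $\Gamma^\mu=\prod_{i>0}\Gamma_i^{\mu_i}$. Let $W$ be the group of signed permutations. For $i\in I$ and $\varepsilon=\pm1$, put
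\begin{gather*}
A_i=\frac{1-q_2}{va}\,\frac{\Pi(y_i)}{(1-x_i^2)(1-y_i^2)}\prod_{j\ne\pm i}\rho(x_i/x_j),\qquad
C_\varepsilon=-\frac{\Pi(\varepsilon)}{2ha}\prod_{i>0}\psi(\varepsilon x_i),\\
\Theta(z)=\frac{\prod_{l=1}^4(1-a_lz)(1-z/a_l)}{(1-z^2)\prod_{l=1}^3(1-q_lz^2)}\prod_{j\in I}\psi(z/x_j).
\end{gather*}

\begin{theorem}\label{rep}
There is a homomorphism $\varpi_n$ from $\E_\F$ to the algebra of difference operators with coefficients in $\F(x_1,\dots,x_n)$, given by
$$B_k\mapsto\sum_{i\in I}y_i^kA_i\Gamma_i+C_1+(-1)^kC_{-1},\qquad\theta(z)\mapsto\Theta(z)\ \text{ expanded at }z=0.$$
\end{theorem}

\begin{proof}
Put $E_i=A_i\Gamma_i$. The image of $B(z)$ is $\sum_i\delta(zy_i)E_i+\sum_\varepsilon\delta(\varepsilon z)C_\varepsilon$, and the images of the $H_m$ are determined by \eqref{theta}. By \eqref{psi}, we have $\Theta(w)/\Gamma_i(\Theta(w))=G(wy_i)/G(w/y_i)$. Taking logarithms, we find
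\begin{equation}\label{eigen}
[H_m,E_i]=c_m(y_i^m-y_i^{-m})E_i.
\end{equation}
The $H_m$ commute with each other and with the $C_\varepsilon$. This proves \eqref{R1}.

Next we expand the left hand side of \eqref{R2}. By \eqref{psi},
$$E_iE_j=G(y_i/y_j)^{-1}E_jE_i\quad(j\ne\pm i),\qquad E_iC_\varepsilon=G(\varepsilon y_i)^{-1}C_\varepsilon E_i.$$
Since $G(u)=-g(1,u)/g(u,1)$, the terms containing these products cancel in pairs. The terms with $E_i^2$ vanish because $g(q_1u,u)=0$. The terms with $C_1C_{-1}$ cancel because $g(1,-1)+g(-1,1)=0$. What remains is $\delta(zw)$ times
\begin{equation}\label{left}
\sum_{i\in I}g(y_i^{-1},y_i)\,A_i\Gamma_i(A_{-i})\big(\delta(z/y_i)+\delta(zy_i)\big)+\sum_\varepsilon2g(\varepsilon,\varepsilon)\,C_\varepsilon^2\,\delta(\varepsilon z).
\end{equation}

The rational function $\Psi(z)=g(z^{-1},z)\Theta(z)$ satisfies $\Psi(z^{-1})=-\Psi(z)$. So the right hand side of \eqref{R2} is $\gamma\delta(zw)$ times the expansion of $\Psi$ at $0$ minus its expansion at $\infty$. This difference equals $\sum_ur_u\delta(z/u)$, where $r_u=\lim_{z\to u}(1-z/u)\Psi(z)$ and $u$ runs over the simple poles $y_i^{\pm1}$ and $\pm1$. We have $r_{1/u}=r_u$. Comparing with \eqref{left}, we need
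$$A_i\Gamma_i(A_{-i})=\gamma\lim_{z\to y_i}(1-z/y_i)\Theta(z),\qquad2C_\varepsilon^2=\gamma\lim_{z\to\varepsilon}(1-\varepsilon z)\Theta(z).$$
Here $\gamma=q_3(1-q_1)(1-q_2)/(1-q_3)$. With $y=y_i$, both sides of the first identity are
$$\frac{(1-q_2)^2}{q_2}\,\frac{\prod_l(1-a_ly)(1-y/a_l)}{(1-y^2)^2(1-q_1y^2)(1-y^2/q_1)}\prod_{j\ne\pm i}\psi(y/x_j).$$
Since $\gamma/g(1,1)=h^{-2}$, both sides of the second are $\Pi(\varepsilon)^2\prod_{i>0}\psi(\varepsilon x_i)^2/(2h^2a^2)$. We have thus obtained a representation of $\widetilde\E$.

Let $S$ be one of the elements of Proposition \ref{pres}. Suppose that its image contains some $\Gamma^\mu$ with a non-zero coefficient. By \eqref{eigen}, $\ad H_m$ multiplies this term by
$$\xi_m(\mu)=c_m\sum_{y\in Y}(y^m-y^{-m}).$$
Here $Y$ is a finite set of elements of the form $s^{2k+1}x_i$, $i\in I$, and it contains no two mutually inverse elements. Hence $J$ vanishes at the point $\xi(\mu)$.

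On each of the two families of wheels, $\xi_1$ has the form $bu+b'u^{-1}$ with $bb'\neq0$. So the map \eqref{xi} is finite on wheels. By lying over, $\xi(\mu)$ is the image of a wheel $\{u_l\}$ over the algebraic closure $\Omega$ of $\F(x_1,\dots,x_n)$. The equality of all power sums gives
$$\sum_l([u_l]-[u_l^{-1}])=\sum_{y\in Y}([y]-[y^{-1}])\quad\text{in }\Z[\Omega^\times].$$
If the $u_l$ do not lie in $\F$, there is no cancellation on the left, and all $u_l$ belong to $Y$. This is impossible, since two of them have ratio $q_2$. If they lie in $\F$, then both sides vanish, and the wheel is stable under inversion. This is also impossible. So $S$ maps to zero.
\end{proof}

\begin{lemma}\label{koorn}
The operator $\varpi_n(B_k)-\sum_{i\in I}y_i^kA_i(\Gamma_i-1)$ belongs to $\F[x^{\pm1}]^W$, and it is constant for $k=0$. Thus $\varpi_n(B_0)$ is, up to a factor and an additive constant, Koornwinder's operator \cite{K} with parameters $(\sigma,t;sa_1,\dots,sa_4)$.
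\end{lemma}

\begin{proof}
Consider the function
$$\Phi(z)=-\frac1{va}\,\frac{\Pi(z)}{(1-z^2)(1-q_3z^2)}\prod_{j\in I}\rho(z/y_j).$$
The limit of $(1-z/u)\Phi(z)$ at $z=u$ is $A_i$ for $u=y_i$, and it is $C_\varepsilon$ for $u=\varepsilon$, by \eqref{psi}. At $u=\pm q_3^{-1/2}$ it is a constant, because there $\rho(u/y_j)\rho(u/y_{-j})=1$.

Apply the residue theorem to $z^{k-1}\Phi(z)\,dz$. The residues at $0$ and $\infty$ lie in $\F[x^{\pm1}]^W$, and they are constants for $k=0$. So the same holds for $\sum_iy_i^kA_i+C_1+(-1)^kC_{-1}$.
\end{proof}

\section{Double affine Hecke algebras}

We recall the necessary facts from \cite{Sa,M}. The affine Weyl group $\Z^n\rtimes W$ acts on $\F(x_1,\dots,x_n)$. Its simple reflections are $r_0:x_1\mapsto q_1/x_1$, the transpositions $r_1,\dots,r_{n-1}$, and $r_n:x_n\mapsto1/x_n$. Put
$$\kappa_0=\frac{(1-sa_3/x_1)(1-sa_4/x_1)}{1-q_1/x_1^2},\qquad\kappa_i=\rho(x_i/x_{i+1}),\qquad\kappa_n=\frac{(1-sa_1x_n)(1-sa_2x_n)}{1-x_n^2}.$$
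The DAHA $\mathbf H_n$ of type $C^\vee C_n$ is generated by $\F[x^{\pm1}]$ and the operators $\kappa_i(r_i-1)$.

Extend the $\kappa_i$ equivariantly to functions $\kappa_\beta$ indexed by the affine roots $\beta=\alpha+k\delta$, where $\alpha$ is a root of $C_n$ and $\delta$ now denotes the null root. Then $\mathbf H_n$ has a basis over $\F[x^{\pm1}]$, indexed by the affine Weyl group, of the form
\begin{equation}\label{pbw}
\Big(\prod_{\beta>0,\ w^{-1}\beta<0}\kappa_\beta\Big)w+\text{terms lower in the Bruhat order}.
\end{equation}
Put $\kappa_\pm=\prod_{\alpha>0}\kappa_{\pm\alpha}$. The symmetrizing idempotent $\mathbf e$ is a non-zero multiple of $\sum_{w\in W}w\circ\kappa_-$. Every element of $\mathbf e\mathbf H_n\mathbf e$ equals $D\mathbf e$ for a unique $W$-invariant difference operator $D=\sum_\mu D_\mu\Gamma^\mu$. These operators form the spherical DAHA $\SH_n$.

\begin{theorem}\label{daha}
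For every $n\ge1$, the image of $\varpi_n$ is $\SH_n$. The intersection of the kernels of the $\varpi_n$ is zero.
\end{theorem}

We order partitions with at most $n$ parts by dominance, allowing different sizes. For such a partition $\mu$, let $W_\mu$ be its stabilizer, and put
$$\mathsf A_\mu=\prod_{\alpha>0}\ \prod_{0\le k<(\alpha,\mu)}\kappa_{\alpha+k\delta}.$$
This function is $W_\mu$-invariant, and $\mathsf A_{\mu+\nu}=\mathsf A_\mu\Gamma^\mu(\mathsf A_\nu)$.

\begin{lemma}\label{lead}
Let $D\in\SH_n$, and let $\mu$ be maximal among the partitions with $D_\mu\ne0$. Then $D_\mu\in\mathsf A_\mu\F[x^{\pm1}]^{W_\mu}$.
\end{lemma}

\begin{proof}
Let $w_0=-1\in W$. The element $w=\Gamma^\mu w_0$ is the longest one in its double coset, so it is Bruhat-maximal in the support of $D\mathbf e$. Its coefficient is a non-zero multiple of $D_\mu\Gamma^\mu(\kappa_+)$.

The positive roots made negative by $w^{-1}$ are the $\alpha+k\delta$ with $\alpha>0$ and $0\le k\le(\alpha,\mu)$. By \eqref{pbw}, the coefficient therefore lies in $\mathsf A_\mu\Gamma^\mu(\kappa_+)\F[x^{\pm1}]$. Invariance under $W_\mu$ follows from the $W$-invariance of $D$.
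\end{proof}

Put $\omega_r=(1^r,0^{n-r})$. Let $f$ be a Laurent polynomial in $r\le n$ variables. Only the products of $E_1,\dots,E_r$, taken in some order, contribute to the coefficient of $\Gamma^{\omega_r}$ in $\varpi_n(B[f])$. Up to a non-zero scalar, this coefficient is $\mathsf A_{\omega_r}\operatorname{sh}(f)$, where
\begin{equation}\label{sh}
\operatorname{sh}(f)=\sum_{w\in S_r}w\Big(f(y_1,\dots,y_r)\prod_{i<j}\rho(x_i/x_j)\,\rho(q_1^{-1}x_j/x_i)\Big).
\end{equation}

\begin{lemma}\label{minuscule}
Let $\phi$ be a symmetric Laurent polynomial in $x_1,\dots,x_r$. The image of $\varpi_n$ contains an operator $D$ with $D_{\omega_r}=\mathsf A_{\omega_r}\phi$, such that $D_\mu=0$ for all partitions $\mu\not\le\omega_r$.
\end{lemma}

\begin{proof}
Take $f=f_0\prod_{i<j}(z_j-q_1z_i)$, and expand $\varpi_n(B[f])$ into products of $r$ factors $E_i$ or $C_\varepsilon$. Suppose that a product shifts some $x_i$, $i\in I$, by at least $q_1^2$. Then one factor raises the exponent from $0$ to $1$, and a later factor raises it from $1$ to $2$. The corresponding arguments of $f$ are $y_i$ and $q_1y_i$, so the term vanishes. This gives the condition on the support.

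By \eqref{sh}, $\operatorname{sh}(f)$ is a non-zero multiple of
$$\sum_{w\in S_r}w\Big(\frac{f_0(y_1,\dots,y_r)\,Z}{\prod_{i<j}(x_j-x_i)}\Big),\qquad Z=\prod_{i<j}(x_j-tx_i)(x_i-q_3x_j).$$
As $f_0$ varies, these functions form an ideal in the ring of symmetric Laurent polynomials. We show that it has no zeros.

Since $t$ and $q_3$ are multiplicatively independent, the coordinates of any point can be arranged so that $Z\neq0$, with equal coordinates adjacent. Choose $f_0$ to vanish to high order at the other arrangements. At this arrangement, let it agree to high order with $Z^{-1}$ times the product of the Vandermonde determinants of the blocks of equal coordinates. Then the sum is non-zero at the point. So the ideal is the whole ring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{daha}]
Taking the logarithm of $\Theta(z)$, we see that $\varpi_n(H_m)$ is a constant plus a non-zero multiple of $\sum_{j\in I}x_j^m$. These elements generate $\F[x^{\pm1}]^W$, which is contained in $\SH_n$.

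Next consider $\mathbf e\,x_1^{-k}\kappa_0(r_0-1)\,\mathbf e$. On symmetric functions, $r_0$ acts as $\Gamma_{-1}$. The product of $\kappa_0$ and the factors of $\kappa_-$ involving $x_1$ is a multiple of $A_{-1}$. The remaining factors of $\kappa_-$ sum to a non-zero constant over the stabilizer of $x_1$. So this element is a non-zero multiple of $\sum_ix_i^kA_i(\Gamma_i-1)\,\mathbf e$. By Lemma \ref{koorn}, we get $\varpi_n(B_k)\in\SH_n$. Thus the image lies in $\SH_n$.

To prove equality, write a partition as $\mu=\omega_{m_1}+\omega_{m_2}+\cdots$ with $m_1\ge m_2\ge\cdots$. Multiply operators from Lemma \ref{minuscule} in this order, and then multiply on the left by $\phi_0\in\F[x^{\pm1}]^W$. The shifts coming from earlier factors rescale $x_1,\dots,x_{m_j}$ by a common scalar. We therefore obtain operators supported on partitions $\le\mu$, with any leading coefficient of the form
$$\mathsf A_\mu\,\phi_0\phi_1\phi_2\cdots,$$
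where $\phi_j$ is symmetric in $x_1,\dots,x_{m_j}$ for $j\geq1$. The products $\phi_0\phi_1\phi_2\cdots$ span $\F[x^{\pm1}]^{W_\mu}$, as one sees from power sums. By Lemma \ref{lead} and induction on the dominance order, the image is all of $\SH_n$.

Finally, let $b\in\E_\F$ be non-zero. By Proposition \ref{pres}, it equals $\sum_jB[f_j]M_j$ plus terms with fewer letters $B$. Here the $M_j$ are distinct monomials in the $H_m$, and the $f_j$ represent non-zero elements of $\V_r\otimes\F$. For $n\geq r$, the coefficient of $\Gamma^{\omega_r}$ in $\varpi_n(b)$ is a non-zero multiple of
$$\mathsf A_{\omega_r}\sum_j\operatorname{sh}(f_j)\,\Gamma^{\omega_r}(\varpi_n(M_j)).$$
Words with fewer letters $B$ do not contribute to this coefficient. For the same reason, $\operatorname{sh}$ factors through $\V_r\otimes\F$. It is a non-zero $\Lambda_r$-linear map to a field, so it is injective by Theorem \ref{shuffle}.

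For large $n$, the finitely many functions $\Gamma^{\omega_r}(\varpi_n(H_m))$ that occur are algebraically independent over $\F(x_1,\dots,x_r)$. Hence the sum is non-zero, and $\varpi_n(b)\neq0$.
\end{proof}

\end{document}
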